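\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\ii{\sqrt{-1}}
\def\p{\partial}
\def\dbar{\bar\partial}
\def\ddb{\ii\,\partial\bar\partial}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{CP}}
\def\Ric{\operatorname{Ric}}
\def\PSH{\operatorname{PSH}}
\def\vp{\varphi}
\def\ep{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[A L\'evy--Gromov type comparison for K\"ahler manifolds]
{A L\'evy--Gromov type comparison theorem for plurisubharmonic functions on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare K\"ahler manifolds with complex space forms, at every scale, assuming only a lower bound for the Ricci curvature. To a polarized K\"ahler manifold we attach a profile, defined by its $\omega$-plurisubharmonic functions, and we prove that the profile is convex in the variable in which the model profile is linear. When the Ricci curvature is at least that of $\CP^n$, this gives sharp bounds, with rigidity, for the volumes of all superlevel sets and for all convex functionals of every $\omega$-plurisubharmonic function.
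\end{abstract}

\maketitle

\section{Introduction}

Under a lower bound for the holomorphic bisectional curvature, a K\"ahler manifold $(M^n,\omega)$ can be compared with a complex space form through its distance function $r$. Li and Wang \cite{LW} did this for the Laplacian of $r$, the volume of balls and the diameter, and Tam and Yu \cite{TY} did it for the complex Hessian of $r$. If the bisectional curvature is at least $1$, the Hessian comparison says that
$$\vp=\log\cos^2(r/\sqrt2)\quad\text{satisfies}\quad \omega+\ddb\vp\ge0;$$
see \cite{Lott,DS1}. In other words, $\vp$ belongs to the class $\PSH(M,\omega)$ of $\omega$-plurisubharmonic functions.

If we only assume $\Ric(\omega)\ge(n+1)\omega$, the distance function loses this property. The Laplacian comparison with $\CP^n$ fails \cite{Liu}, and for $n\ge2$ the Einstein product of $n$ copies of $\CP^1$ has larger diameter than $\CP^n$. Nevertheless $\CP^n$ remains extremal for several global invariants. This is classical for the first eigenvalue (see \cite{Futaki,TY}). For the total volume it is a theorem of K.~Zhang \cite{Zhang}, following the K\"ahler--Einstein case in \cite{BB,Fujita}; see \cite{DS2,LMZ} for another proof and for the gap below the maximum. For the number of anticanonical sections it was proved by Lyu and Zhang \cite{LZ}. These results do not provide a comparison at all scales, of the kind that the theorems of Bishop--Gromov and L\'evy--Gromov provide in Riemannian geometry. We will show that there is such a comparison, if the single function $\log\cos^2(r/\sqrt2)$ is replaced by the whole class $\PSH(M,\omega)$.

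Let $M$ be compact and connected, let $V$ be its volume and $\mu$ the normalized volume measure, and let $V_0=(2\pi)^n/n!$ be the volume of $\CP^n$. For $K\in\R$ and $0<v<1$ put
$$
T(v)=\sup\Big\{\int_M\frac{1-e^{-(n+1)K\vp_+}}{(n+1)K}\,d\mu\ :\ \vp\in\PSH(M,\omega),\ \mu(\vp>0)\le v\Big\},
$$
where $\vp_+=\max(\vp,0)$ and the integrand means $\vp_+$ if $K=0$. Our main result (Theorem \ref{profile-t}) is:

{\it Suppose $\Ric(\omega)\ge(n+1)K\omega$. If $K\le0$, suppose also that $[\omega]$ is a real linear combination of Chern classes of holomorphic line bundles. Then $T(v)$ is a convex function of $v^{1+1/n}$. The ratio $(n+1)T(v)/v^{1+1/n}$ is nondecreasing, and tends to $(V/V_0)^{1/n}$ as $v\to0$.}

For geodesic balls in the space form of holomorphic sectional curvature $2K$ the corresponding relation is exactly linear. The theorem is a K\"ahler counterpart of the concavity of the isoperimetric profile \cite{BP,Bayle}, which implies the L\'evy--Gromov inequality. In the same way, it implies the following (Theorems \ref{absolute-t} and \ref{level-t}):

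{\it Suppose $\Ric(\omega)\ge(n+1)\omega$. Then for all $\vp\in\PSH(M,\omega)$ and $t>0$,
$$
\int_M\big(1-e^{-(n+1)\vp_+}\big)d\mu\le\mu(\vp>0)^{1+\frac1n},\qquad
\mu\big(\vp>\sup_M\vp-t\big)\ge(1-e^{-t})^n .
$$
A single nontrivial case of equality forces $(M,\omega)$ to be $\CP^n$ with the Fubini--Study metric.}

For $\vp=\log\cos^2(r/\sqrt2)$ the second inequality is the lower bound for the relative volume of balls in \cite{LW}. So this consequence of the Hessian comparison holds for every $\omega$-plurisubharmonic function, and needs only the Ricci bound. It is also a sharp Remez inequality, see Corollary \ref{remez-c}. Our last result (Theorem \ref{convex-t}) compares all convex functionals:

{\it Suppose $\Ric(\omega)\ge(n+1)\omega$, $k>0$, $\vp\in\PSH(M,\omega)$ and $\int_Me^{k\vp}d\mu=1$. For every continuous convex function $\Phi$ on $[0,\infty)$, the integral $\int_M\Phi(e^{k\vp})d\mu$ is at most its value for $\CP^n$ and $\vp=\log\cos^2(r/\sqrt2)+\text{const}$.}

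When $M=\CP^n$ and $e^{k\vp}$ is the squared norm of a section of $\mathcal O(k)$, this is the theorem of Lieb and Solovej \cite{LS}, whose proof uses the action of the unitary group. In complex dimension one, inequalities of this type follow from the isoperimetric inequality by the level set method of Nicola and Tilli \cite{NT}; see \cite{Kulikov,Frank,KNOT}. That route is not available for $n\ge2$, where large geodesic balls are not isoperimetric even in $\CP^n$.

Our proof is a maximum principle on a space of holomorphic sections. As in Berndtsson's work on the complex Pr\'ekopa theorem \cite{Ber1,Ber2}, we estimate a second derivative by H\"ormander's theorem. Such an estimate requires orthogonality to holomorphic sections, which is usually obtained from a symmetry. Here it is the Euler--Lagrange equation at the maximum; extremal sections play a related role in \cite{BPa}. The positive term left over in H\"ormander's estimate then produces the exponent $1+1/n$. The volume bound $V\le V_0$ comes out of the argument, but for rigidity we use the equality case of \cite{Zhang}. We make no claim about the isoperimetric inequality for arbitrary sets.

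In \S2 we prove the convexity of the profile. In \S3 we compare the volumes of level sets, and in \S4 we compare convex functionals.

\section{Profile comparison}

Let $(M^n,\omega)$ be a compact connected K\"ahler manifold, with $\omega=\ii g_{\alpha\bar\beta}dz^\alpha\wedge d\bar z^\beta$. We write
$$\Ric(\omega)=-\ddb\log\det g,\quad \Delta f=g^{\alpha\bar\beta}f_{\alpha\bar\beta},\quad |\p f|^2=g^{\alpha\bar\beta}f_\alpha f_{\bar\beta}=\tfrac12|\nabla f|^2,$$
and $dV=\omega^n/n!$, $d\mu=dV/V$. The Fubini--Study form is $\ddb\log|Z|^2$, and its Ricci curvature is $n+1$. The curvature form of a Hermitian line bundle $(L,h)$ is $-\ddb\log h\in2\pi c_1(L)$.

We use the following standard facts (see \cite{GZ,BK}). For $\vp\in\PSH(M,\omega)$ the supremum equals the essential supremum, and $\vp$ is a decreasing limit of smooth $\omega$-plurisubharmonic functions. The set $\{\vp\in\PSH(M,\omega):\sup\vp=0\}$ is compact in $L^1$.

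\begin{defn}
Fix $K\in\R$. Let $\kappa=(n+1)K$ and $E(t)=\int_0^{t_+}e^{-\kappa\tau}d\tau$. For $0<v<1$ the {\it profile} of $(M,\omega)$ is
$$T(v)=\sup\Big\{\int_ME(\vp)\,d\mu:\ \vp\in\PSH(M,\omega),\ \mu(\vp>0)\le v\Big\}.$$
We also put $\Lambda(v)=(n+1)T(v)/v^{1+1/n}$.
\end{defn}

The space form of holomorphic sectional curvature $2K$ has the K\"ahler potential $f=K^{-1}\log(1+K|z|^2)$. Let $s_K(t)=(1-e^{-Kt})/K$. (For $K=0$ read $f=|z|^2$ and $s_0(t)=t$.) The sets $\{f<t\}$ are geodesic balls, and direct integration gives
\begin{equation}\label{model-e}
\int_{\{f<t\}}dV=V_0\,s_K(t)^n,\qquad \int E(t-f)\,dV=\frac{V_0}{n+1}\,s_K(t)^{n+1}.
\end{equation}
This is the linear relation mentioned in the introduction.

\begin{lem}\label{small-l}
$T$ is finite and nondecreasing, and $\lim_{v\to0}\Lambda(v)=(V/V_0)^{1/n}$.
\end{lem}

\begin{proof}
Suppose $\mu(\vp_j>0)\le v_j$ and $\sup\vp_j\to c\in(0,\infty]$. Along a subsequence, $\vp_j-\sup\vp_j$ converges almost everywhere to some $\psi\in\PSH(M,\omega)$ with $\sup\psi=0$. Then $\liminf v_j\ge\mu(\psi>-c)$ along this subsequence. The right side is positive, and equals $1$ if $c=\infty$. Hence the competitors for $T(v)$ are uniformly bounded above, by a bound which tends to $0$ with $v$. So $T$ is finite, and $E(\vp)=(1+o(1))\vp_+$ uniformly as $v\to0$. Monotonicity is clear.

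Choose local coordinates and a local potential $f=|z|^2+O(|z|^3)$ of $\omega$. For small $t$, the function $(t-f)_+$ extended by zero lies in $\PSH(M,\omega)$. By \eqref{model-e} with $K=0$ we get $\liminf_{v\to0}\Lambda(v)\ge(V/V_0)^{1/n}$.

Conversely, let $\vp$ be a competitor for $T(v)$ and $\psi=\vp_+$. Then $\psi\in\PSH(M,\omega)$ is bounded and nonnegative, and $\Delta\psi\ge-n$. By smoothing and integrating by parts, $\int|\nabla\psi|^2dV\le2n\int\psi\,dV$. Sets of sufficiently small volume satisfy the Euclidean isoperimetric inequality up to a factor arbitrarily close to $1$ \cite{BM}. So for small $v$ the Schwarz rearrangement $\psi^*$ satisfies $\int|\nabla\psi^*|^2\le(1+\ep)\int|\nabla\psi|^2dV$. It vanishes outside the ball $B\subset\R^{2n}$ of volume $Vv$, whose radius $\rho$ is given by $Vv=V_0(\rho^2/2)^n$. Pairing $\psi^*$ with the torsion function $(\rho^2-|x|^2)/4n$ gives
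$$\Big(\int_B\psi^*\Big)^2\le\frac{Vv\,\rho^2}{4n(n+1)}\int_B|\nabla\psi^*|^2 .$$
Therefore $(n+1)\int\psi\,d\mu\le(1+\ep)(V/V_0)^{1/n}v^{1+1/n}$.
\end{proof}

In the rest of this section we assume:
\begin{equation}\label{assume-e}
\Ric(\omega)\ge\kappa\omega,\qquad [\omega]\in\operatorname{span}_\R\{c_1(L):L\in\operatorname{Pic}(M)\}.
\end{equation}
If $K>0$ the second condition is automatic, since $H^{2,0}(M)=0$ by the Bochner formula. The following approximation is standard.

\begin{lem}\label{approx-l}
Let $\vp\in\PSH(M,\omega)$. There are K\"ahler forms $\omega_j$, real numbers $\kappa_j$, integers $m_j$, Hermitian line bundles $L_j$ with curvature form $m_j\omega_j$, and sections $s_j\in H^0(M,L_j)$, such that:
\begin{enumerate}
\item[(i)] $\omega_j\to\omega$ smoothly, $\kappa_j\to\kappa$, $m_j\to\infty$ and $\Ric(\omega_j)\ge\kappa_j\omega_j$;
\item[(ii)] the functions $m_j^{-1}\log|s_j|^2$ are uniformly bounded above and converge to $\vp$ almost everywhere.
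\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{assume-e} we can perturb $(1+1/j)\omega$ by a small harmonic $(1,1)$-form to obtain $\omega_j>\omega$, with $[\omega_j]/2\pi$ rational and $\omega_j\to\omega$ smoothly. The numbers $\kappa_j$ then exist. Choose smooth $\vp_j\in\PSH(M,\omega)$ converging to $\vp$ in $L^1$.

Fix $j$. Let $(L,h)$ have curvature form $l\omega_j$ with $l\in\mathbb N$, and put $m=lq$ with $q$ large. The metric $he^{-l\vp_j}$ is positively curved. So the Bergman function $B_q=\sum_i|\sigma_i|^2e^{-m\vp_j}$, formed with an orthonormal basis $\sigma_i$ of $H^0(M,L^q)$ for the metric $h^qe^{-m\vp_j}$, satisfies $|\log B_q|=O(\log q)$ uniformly \cite{Zel}. Let $s=\sum c_i\sigma_i$ with independent standard complex Gaussian coefficients. At every point, $|s|^2e^{-m\vp_j}/B_q$ has the distribution of $|c_1|^2$. Hence the expected $L^1$ norm of $\log|s|^2-m\vp_j$ is $O(\log q)$. We may thus choose $m_j=m\ge j$, $L_j=L^q$ and $s_j$ with $\|m_j^{-1}\log|s_j|^2-\vp_j\|_{L^1}\le1/j$.

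For large $j$ the functions $m_j^{-1}\log|s_j|^2$ lie in $\PSH(M,2\omega)$ and are bounded in $L^1$, so they are uniformly bounded above. Passing to a subsequence gives (ii).
\end{proof}

We now define finite dimensional versions of $\int E(\vp)d\mu$ and $\mu(\vp>0)$. For $|\delta|\le\frac14$, consider the following functions of $u\in\R$:
\begin{gather*}
p=\frac{e^{u/2}}{1+e^{u/2}},\qquad w=(1+2\delta)\,p^2(1-p)^{2\delta},\\
a=\int_{-\infty}^uw,\qquad b=\delta a+w .
\end{gather*}
Since $p'=\frac12p(1-p)$, we have $\xi:=w'/w=1-(1+\delta)p$. Put
\begin{equation}\label{ab-e}
\alpha=\delta+\xi=(1+\delta)(1-p),\qquad\beta=-\xi'=\tfrac12(1+\delta)p(1-p).
\end{equation}
Both are positive. Moreover $b'=\alpha w$, so
\begin{equation}\label{b-e}
b=2(1+\delta)(1+2\delta)\int_0^pq(1-q)^{2\delta}dq,
\end{equation}
and $b$ increases from $0$ to $1$.

Let $(L,h)$ be a Hermitian line bundle whose curvature form $\eta$ is K\"ahler, and let $\nu$ be the normalized volume measure of $\eta$. For $s\in H^0(M,L)$ define
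\begin{equation}\label{AF-e}
A(s)=\int_Ma(\log|s|^2)\,d\nu,\qquad F(s)=\int_Mb(\log|s|^2)\,d\nu .
\end{equation}
Note that $w(\log|z|^2)=(1+2\delta)|z|^2(1+|z|)^{-2-2\delta}$. Thus $a$, $b$ and $\int_{-\infty}^ub$, evaluated at $u=\log|z|^2$, are analytic in $|z|$ and are $O(|z|^2)$ at the origin. They are therefore $C^2$ functions of $z\in\C$. In particular $A$ and $F$ are $C^2$ functions on $H^0(M,L)$.

The next lemma is the main step.

\begin{lem}\label{key-l}
Suppose $\Ric(\eta)\ge\delta\eta$. Let $0<\gamma<1/n$ and $R>0$. If $A-RF^{1+\gamma}$ has a local maximum at $s\ne0$, then at $s$
\begin{equation}\label{key-e}
(1-n\gamma)^2F^{2+\gamma}\le\frac9R\,(F-\delta A).
\end{equation}
\end{lem}

\begin{proof}
Let $U=\{s\ne0\}$ and $u=\log|s|^2$. On $U$ we have $\ddb u=-\eta$. All the functions above are evaluated at $u$, all integrals are taken with respect to $\nu$, and $Q=|\p u|^2_\eta$. A dot denotes the derivative at $\tau=0$ along the ray $e^{\tau/2}s$, on which $u$ becomes $u+\tau$. Put
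$$y=\int w=F-\delta A>0,\qquad N=\int\alpha w>0,\qquad\lambda=R(1+\gamma)F^\gamma .$$
Then
\begin{equation}\label{dot-e}
\dot A=y,\quad \dot F=N=\delta y+\dot y,\quad\dot y=\int\xi w,\quad\ddot y=\int(\xi^2-\beta)w .
\end{equation}

{\it Step 1: the first variation.} Varying $s$ in the directions $\sigma$ and $\ii\sigma$, we get
$$\int(1-\lambda\alpha)\,\langle s,\sigma\rangle_h\,\frac{w}{|s|^2}=0\qquad\text{for all }\sigma\in H^0(M,L).$$
For $\sigma=s$ this reads
\begin{equation}\label{lambda-e}
y=\lambda N .
\end{equation}
Hence $1-\lambda\alpha=-\lambda(\xi-\dot y/y)$. So the section
$$\zeta=(\xi-\dot y/y)\,s$$
is $L^2$-orthogonal to $H^0(M,L)$ for the metric $\tilde h=h\,w/|s|^2$. The factor $w/|s|^2$ extends to a positive continuous function on $M$.

{\it Step 2: H\"ormander's estimate.} On $U$ the curvature form of $\tilde h$ is
$$\Theta=\eta+\ddb(u-\log w)=\xi\eta+\beta\ii\,\p u\wedge\dbar u .$$
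Therefore
$$\Theta+\Ric(\eta)\ge\Omega:=\alpha\eta+\beta\ii\,\p u\wedge\dbar u>0 .$$
Since $L$ is ample, $U$ is Stein. By the $L^2$ estimate of H\"ormander and Demailly \cite[Ch.~VIII, \S6]{Dem}, there is a section $\zeta_0$ of $L$ over $U$ with $\dbar\zeta_0=\dbar\zeta$ and $\int|\zeta_0|^2_{\tilde h}\le\int|\dbar\zeta|^2_{\Omega,\tilde h}$. Here $\dbar\zeta=-\beta\,\dbar u\otimes s$, so
$$|\dbar\zeta|^2_{\Omega,\tilde h}=\frac{\beta^2Qw}{\alpha+\beta Q}=\beta w-\frac{\alpha\beta w}{\alpha+\beta Q},$$
which is bounded. The difference $\zeta_0-\zeta$ is holomorphic and square integrable on $U$, so it extends to an element of $H^0(M,L)$. By Step 1, $\int|\zeta|^2_{\tilde h}\le\int|\zeta_0|^2_{\tilde h}$. Since $\int|\zeta|_{\tilde h}^2=\int\xi^2w-\dot y^2/y$, we obtain from \eqref{dot-e} that
\begin{equation}\label{horm-e}
\ddot y\le\frac{\dot y^2}{y}-I,\qquad\text{where}\quad I=\int\frac{\alpha\beta w}{\alpha+\beta Q}.
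\end{equation}

{\it Step 3: a lower bound for $I$.} The function $\int_{-\infty}^ub$ is $C^2$ on $M$, and its $\eta$-Laplacian on $U$ is $\alpha wQ-nb$. Integrating over $M$ gives
$$\int\alpha wQ=nF .$$
By \eqref{ab-e},
$$\Big(\frac{\alpha^2w}{\beta}\Big)^2=4(1+\delta)(1+2\delta)(1-p)^{1+2\delta}\,\alpha w\le9\,\alpha w ,$$
so $\int\alpha^2w/\beta\le3\sqrt N$. The Cauchy--Schwarz inequality now yields
\begin{equation}\label{I-e}
N^2\le I\int\frac{\alpha w(\alpha+\beta Q)}{\beta}\le I\,\big(nF+3\sqrt N\big).
\end{equation}

{\it Step 4: the second variation.} By \eqref{dot-e}, \eqref{horm-e} and \eqref{lambda-e},
$$\ddot F=\delta\dot y+\ddot y\le\frac{\dot yN}{y}-I=\frac{\dot y}{\lambda}-I .$$
Since $s$ is a local maximum,
$$0\ge\dot y-\lambda\ddot F-\frac{\gamma\lambda N^2}{F}\ge\lambda\Big(I-\frac{\gamma N^2}{F}\Big).$$
Combining this with \eqref{I-e} gives $F\le\gamma(nF+3\sqrt N)$, and so $(1-n\gamma)^2F^2\le9N$. Finally, $N=y/\lambda\le(F-\delta A)/(RF^\gamma)$. This proves \eqref{key-e}.
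\end{proof}

Given data as in Lemma \ref{approx-l}(i), let $A_j$ and $F_j$ be the functions \eqref{AF-e} on $H^0(M,L_j)$, with $\eta=m_j\omega_j$ and $\delta=\delta_j=\kappa_j/m_j$. For large $j$ we have $|\delta_j|\le\frac14$, and $\Ric(\eta)\ge\delta_j\eta$ always.

\begin{lem}\label{limit-l}
Let $\sigma_j\in H^0(M,L_j)$. Suppose $\psi_j=m_j^{-1}\log|\sigma_j|^2$ converges almost everywhere to $\psi:M\to[-\infty,\infty]$. Then
$$\mu(\psi>0)\le\liminf F_j(\sigma_j)\le\limsup F_j(\sigma_j)\le\mu(\psi\ge0).$$
If the $\psi_j$ are uniformly bounded above, then $A_j(\sigma_j)/m_j\to\int_ME(\psi)d\mu$.
\end{lem}

\begin{proof}
The density of the normalized measure of $\omega_j$ with respect to $\mu$ tends to $1$ uniformly. By \eqref{b-e}, $b(u)\to0$ as $u\to-\infty$ and $b(u)\to1$ as $u\to\infty$, uniformly in $|\delta|\le\frac14$. The first claim follows from Fatou's lemma.

For the second, write $a(m_jx)/m_j=\int_{-\infty}^xw(m_j\tau)d\tau$. The integrand tends to $0$ for $\tau<0$ and to $e^{-\kappa\tau}$ for $\tau>0$. It is bounded by $3e^\tau$ and by $3e^{|\kappa_j|\tau}$ respectively. Apply dominated convergence, first in $\tau$ and then on $M$.
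\end{proof}

\begin{thm}\label{profile-t}
Let $(M^n,\omega)$ be a compact connected K\"ahler manifold satisfying \eqref{assume-e}. Then $T(v)$ is a convex function of $v^{1+1/n}$ for $0<v<1$. The function $\Lambda$ is nondecreasing, and $\Lambda(0+)=(V/V_0)^{1/n}$.
\end{thm}

\begin{proof}
It is enough to prove convexity with respect to $v^{1+\gamma}$ for each $0<\gamma<1/n$, since we can then let $\gamma\to1/n$. Fix $0<v_1<v<v_2<1$, and choose $c_0,c_1$ so that
$$\ell(x)=c_0+c_1x^{1+\gamma}$$
agrees with $T$ at $v_1$ and $v_2$. We have to show $T(v)\le\ell(v)$. Since $T$ is nondecreasing, $c_1\ge0$, and the case $c_1=0$ is trivial.

Suppose that $c_1>0$ and $T(v)>\ell(v)$. Subtracting a small constant from a competitor, we find $\vp\in\PSH(M,\omega)$ and $\ep>0$ with
$$\mu(\vp\ge0)\le v,\qquad\int_ME(\vp)d\mu>\ell(v)+\ep .$$
Apply Lemma \ref{approx-l} to $\vp$. Consider
$$G_j=\frac{A_j}{m_j}-\ell\big(\max(F_j,v_1)\big)\quad\text{on}\quad D_j=\{s\in H^0(M,L_j):F_j(s)\le v_2\}.$$
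The set $D_j$ is compact. Indeed, a sequence of sections tending to infinity has a subsequence whose pointwise norms tend to infinity almost everywhere, and along it $F_j\to1$. By Lemma \ref{limit-l}, for large $j$ we have $s_j\in D_j$ and $G_j(s_j)\ge\ep$. Let $\sigma_j$ be a maximum point of $G_j$ on $D_j$. Then $G_j(\sigma_j)\ge\ep$, and $\sigma_j\neq0$ because $G_j(0)=-T(v_1)\le0$.

Put $\psi_j=m_j^{-1}\log|\sigma_j|^2\in\PSH(M,\omega_j)$. For large $j$ these functions lie in $\PSH(M,2\omega)$. Along a subsequence, $\psi_j-\sup\psi_j$ therefore converges in $L^1$ and almost everywhere. If $\sup\psi_j\to\infty$, then $F_j(\sigma_j)\to1$ by Lemma \ref{limit-l}, which is impossible. If $\sup\psi_j\to-\infty$, then $A_j(\sigma_j)/m_j\to0$, which contradicts $G_j(\sigma_j)\ge\ep$. So we may assume that the $\psi_j$ are uniformly bounded above and converge almost everywhere to some $\psi\in\PSH(M,\omega)$, and that $F_j(\sigma_j)\to v_*\le v_2$.

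Let $\bar v=\max(v_*,v_1)$. By Lemma \ref{limit-l}, $\mu(\psi>0)\le\bar v$ and
$$T(\bar v)\ge\int_ME(\psi)d\mu\ge\ell(\bar v)+\ep .$$
Thus $\bar v$ is neither $v_1$ nor $v_2$, which means $v_1<v_*<v_2$. Consequently, for large $j$, the section $\sigma_j$ is a local maximum of $A_j-m_jc_1F_j^{1+\gamma}$. By Lemma \ref{key-l},
$$(1-n\gamma)^2F_j(\sigma_j)^{2+\gamma}\le\frac9{m_jc_1}\Big(F_j(\sigma_j)-\kappa_j\frac{A_j(\sigma_j)}{m_j}\Big).$$
The expression in parentheses is bounded, so the right side tends to $0$. This contradicts $v_*>v_1$, and convexity is proved.

By Lemma \ref{small-l}, $T(0+)=0$. A convex function of $x$ which tends to $0$ at $x=0$ has nondecreasing quotient by $x$. Hence $\Lambda$ is nondecreasing, and its limit is given by Lemma \ref{small-l}.
\end{proof}

\section{Volume comparison for level sets}

When $K>0$, the profile is bounded for a trivial reason, and convexity carries this bound to all scales. We normalize $K=1$.

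\begin{thm}\label{absolute-t}
Let $(M^n,\omega)$ be a compact connected K\"ahler manifold with $\Ric(\omega)\ge(n+1)\omega$. Then for every $\vp\in\PSH(M,\omega)$,
\begin{equation}\label{absolute-e}
\int_M\big(1-e^{-(n+1)\vp_+}\big)d\mu\le\mu(\vp>0)^{1+\frac1n}.
\end{equation}
Equality holds for some $\vp$ with $0<\mu(\vp>0)<1$ if and only if $(M,\omega)$ is holomorphically isometric to $\CP^n$ with the Fubini--Study metric.
\end{thm}

\begin{proof}
The inequality is trivial if $\mu(\vp>0)$ is $0$ or $1$. Since $(n+1)E\le1$, we have $\Lambda(v)\le v^{-1-1/n}$. As $\Lambda$ is nondecreasing, letting $v\to1$ shows that $\Lambda\le1$ on $(0,1)$. This proves \eqref{absolute-e}.

Suppose equality holds with $0<\mu(\vp>0)<1$. Then $(n+1)T(v)-v^{1+1/n}$ is a nonpositive convex function of $v^{1+1/n}$ which vanishes at an interior point. So it vanishes identically, and $V=V_0$ by Lemma \ref{small-l}. By \cite{Zhang}, a compact K\"ahler manifold with $\Ric(\omega)\ge(n+1)\omega$ and $V=V_0$ is holomorphically isometric to $\CP^n$. Conversely, by \eqref{model-e}, equality holds on $\CP^n$ for $\vp=t+\log(|Z_0|^2/|Z|^2)$.
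\end{proof}

\begin{rem}
The proof gives $(V/V_0)^{1/n}=\Lambda(0+)\le1$ without using \cite{Zhang}. So the volume bound is the limit of \eqref{absolute-e} at small scales.
\end{rem}

We now apply these results to all translates of a given $\vp\in\PSH(M,\omega)$. For $t\in\R$ put
$$f(t)=\mu(\vp>-t),\quad Y(t)=\int_ME(\vp+t)\,d\mu,\quad z(t)=\big((n+1)Y(t)\big)^{\frac1{n+1}}.$$
The function $Y$ is locally Lipschitz, and it is positive exactly for $t>-\sup\vp$. Since $E'=1-\kappa E$ on $(0,\infty)$, for almost every $t$ we have
\begin{equation}\label{ode-e}
f=Y'+\kappa Y,\qquad\text{that is,}\qquad f=z^n(z'+Kz)\ \text{ where }z>0 .
\end{equation}

\begin{thm}\label{level-t}
Let $(M^n,\omega)$ be a compact connected K\"ahler manifold, let $\vp\in\PSH(M,\omega)$ and let $t>0$.
\begin{enumerate}
\item[(i)] If \eqref{assume-e} holds, then for every $0<v<1$,
$$\mu\big(\vp>\sup\vp-t\big)\ge\min\Big\{v,\ \Big(\frac{s_K(t)}{\Lambda(v)}\Big)^n\Big\}.$$
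\item[(ii)] If $\Ric(\omega)\ge(n+1)\omega$, then
\begin{equation}\label{level-e}
\mu\big(\vp>\sup\vp-t\big)\ge(1-e^{-t})^n .
\end{equation}
If equality holds for some $\vp$ and $t$, then $(M,\omega)$ is holomorphically isometric to $\CP^n$ with the Fubini--Study metric.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume $\sup\vp=0$, so that $z(0)=0$.

(i) Suppose $f(t)<v$, and let $c=\Lambda(v)^{-n/(n+1)}$. On $(0,t]$ we have $0<f<v$, so $z^{n+1}\le\Lambda(v)f^{1+1/n}$ by Theorem \ref{profile-t}. That is, $f\ge cz^n$. By \eqref{ode-e}, $z'+Kz\ge c$, and hence $z(t)\ge c\,s_K(t)$. Therefore $f(t)\ge c^{n+1}s_K(t)^n$, as claimed.

(ii) Applying \eqref{absolute-e} to $\vp+t$ and using \eqref{ode-e} with $K=1$, we get
\begin{equation}\label{mono-e}
f\ge z^n,\qquad e^t\big(1-z(t)\big)\ \text{ is nonincreasing on }\{z>0\}.
\end{equation}
So $f(t)\ge z(t)^n\ge(1-e^{-t})^n$. If equality holds in \eqref{level-e}, then $f(t)=z(t)^n\in(0,1)$. This is the equality case of Theorem \ref{absolute-t} for $\vp+t$.
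\end{proof}

Part (i) is the analogue of the Bishop--Gromov lower bound for small balls in terms of one large ball. The function $V_0s_K(t)^n$ is the model volume in \eqref{model-e}, and $\Lambda(v)^{-n}$ plays the role of the volume ratio at the large scale.

\begin{cor}\label{remez-c}
Let $(M^n,\omega)$ be a compact connected K\"ahler manifold with $\Ric(\omega)\ge(n+1)\omega$, and let $\vp\in\PSH(M,\omega)$. For every Borel set $S$ with $\mu(S)>0$,
$$\sup_M\vp\le\sup_S\vp-\log\Big(1-\big(1-\mu(S)\big)^{1/n}\Big).$$
Moreover, if $\sup_M\vp=0$ and $0<c<1$, then
$$\int_M(-\vp)\,d\mu\le\sum_{j=1}^n\frac1j,\qquad\int_Me^{-c\vp}d\mu\le\prod_{j=1}^n\frac j{j-c}.$$
All three estimates are attained on $\CP^n$.
\end{cor}

\begin{proof}
Let $t=\sup_M\vp-\sup_S\vp$, which is finite. If $t>0$, then \eqref{level-e} gives $1-\mu(S)\ge(1-e^{-t})^n$, and the first estimate follows. The other two are obtained by integrating \eqref{level-e} in $t$. On $\CP^n$, equality holds for $\vp=\log(|Z_0|^2/|Z|^2)$, with $S$ a sublevel set of $\vp$.
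\end{proof}

\section{Comparison of convex functionals}

On $\CP^n$ the function $x=|Z_0|^2/|Z|^2$ is distributed on $[0,1]$ with density $n(1-x)^{n-1}$. For real $k>0$, the mean of $x^k$ is $1/N_k$, where
$$N_k=\prod_{j=1}^n\Big(1+\frac kj\Big).$$

\begin{thm}\label{convex-t}
Let $(M^n,\omega)$ be a compact connected K\"ahler manifold with $\Ric(\omega)\ge(n+1)\omega$. Let $k>0$, and let $\vp\in\PSH(M,\omega)$ satisfy $\int_Me^{k\vp}d\mu=1$. Then for every continuous convex function $\Phi:[0,\infty)\to\R$,
\begin{equation}\label{convex-e}
\int_M\Phi(e^{k\vp})\,d\mu\le n\int_0^1\Phi(N_kx^k)(1-x)^{n-1}dx .
\end{equation}
If equality holds for a strictly convex $\Phi$, then $(M,\omega)$ is holomorphically isometric to $\CP^n$ with the Fubini--Study metric.
\end{thm}

\begin{proof}
Let $\vp_0=\log(Cx)$ on $\CP^n$, where $C^k=N_k$. Let $f_0,Y_0,z_0$ be the functions of \S3 associated with $\vp_0$. By \eqref{model-e},
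$$z_0(t)=(1-e^{-t}/C)_+,\qquad f_0=z_0^n .$$
We first prove \eqref{convex-e} for $\Phi(y)=(y-e^{-k\tau})_+$, where $\tau\in\R$. By \eqref{ode-e} and an integration by parts,
\begin{align}
\int_M(e^{k\vp}-e^{-k\tau})_+d\mu&=\int_{-\infty}^\tau ke^{-kt}f\,dt\notag\\
&=ke^{-k\tau}Y(\tau)+k(k+n+1)\int_{-\infty}^\tau e^{-kt}Y\,dt.\label{hinge1-e}
\end{align}
By the normalization of $\vp$, we also have
\begin{equation}\label{hinge2-e}
\int_M(e^{k\vp}-e^{-k\tau})_+d\mu=1-\int_\tau^\infty ke^{-kt}f\,dt .
\end{equation}
The same formulas hold for $\vp_0$.

If $z\le z_0$ on $(-\infty,\tau]$, the desired inequality follows from \eqref{hinge1-e}. Otherwise $z(t_1)>z_0(t_1)$ for some $t_1\le\tau$. Then $z(t_1)>0$ and $e^{t_1}(1-z(t_1))<1/C$. The statement \eqref{mono-e} does not depend on the normalization of $\vp$, and it shows that $z>z_0$ on $[t_1,\infty)$. Hence $f\ge z^n\ge f_0$ on $[\tau,\infty)$, and the inequality follows from \eqref{hinge2-e}.

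Since $e^{k\vp}$ and $e^{k\vp_0}$ have the same mean, \eqref{convex-e} is an equality for affine $\Phi$. So it also holds for $\Phi(y)=(c-y)_+$, $c>0$. A general $\Phi$ differs by an affine function from
$$\int_{(0,1]}(c-y)_+\,d\Phi'(c)+\int_{(1,\infty)}(y-c)_+\,d\Phi'(c),$$
where $\Phi'$ is the right derivative. Thus \eqref{convex-e} follows from Tonelli's theorem.

If $\Phi$ is strictly convex, the measure $d\Phi'$ has full support. Equality in \eqref{convex-e} then forces equality for $(y-c)_+$ for all $c>0$, by continuity in $c$. So $\vp$ and $\vp_0$ have the same distribution, equality holds in \eqref{level-e}, and Theorem \ref{level-t}(ii) applies.
\end{proof}

\begin{cor}\label{section-c}
Let $(M^n,\omega)$ be as in Theorem \ref{convex-t}, and let $(L,h)$ be a Hermitian holomorphic line bundle whose curvature form is at most $k\omega$, $k>0$. Let $s\in H^0(M,L)$ with $\int_M|s|^2d\mu=1$. Then \eqref{convex-e} holds with $|s|^2$ in place of $e^{k\vp}$. Moreover, for every Borel set $S\subset M$,
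$$\int_S|s|^2d\mu\le nN_k\int_{1-\mu(S)^{1/n}}^1x^k(1-x)^{n-1}dx .$$
\end{cor}

\begin{proof}
The function $\vp=k^{-1}\log|s|^2$ lies in $\PSH(M,\omega)$, which gives the first claim. For the second, let $c=N_k(1-\mu(S)^{1/n})^k$. Then $\int_S|s|^2d\mu\le c\,\mu(S)+\int_M(|s|^2-c)_+d\mu$, and we apply \eqref{convex-e} to the last term.
\end{proof}

\begin{rem}
For integer $k$, the right side in Corollary \ref{section-c} is the mass of the normalized section $Z_0^k$ of $\mathcal O(k)$ in the ball of relative volume $\mu(S)$ centered at $[1:0:\dots:0]$. So the estimate is sharp. Shrinking $S$ to a point gives $|s|^2\le N_k$, and hence $h^0(M,L)\le N_k$. For a K\"ahler--Einstein Fano manifold and $L=K_M^{-m}$, this recovers the bound $h^0(M,K_M^{-m})\le h^0(\CP^n,K_{\CP^n}^{-m})$ of \cite{LZ}.
\end{rem}

\end{document}
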